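\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
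\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}

\subjclass[2020]{14E08, 14P99, 14G20, 11E25}

\title{Quaternion norms and rationality in real and $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rationality is not a deformation invariant of complex varieties. We show that over the real and $p$-adic numbers it fails to be locally constant even in smooth families whose members are all geometrically rational. Over the reals, we give a connected family of such sixfolds in which the rational fibers and the stably irrational fibers are both dense.
\end{abstract}

\section{Introduction}

This paper concerns the way rationality varies in families over local fields. For a smooth projective morphism $\pi\colon \Xc \to B$ over a local field $k$, we are interested in the \textit{rational locus}
\[ \Rat(\pi) \coloneqq \left\{ b \in B(k) \ \middle|\ \Xc_b \text{ is rational over } k \right\}, \]
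viewed as a subset of $B(k)$ with its analytic topology.

For $k = \C$, Hassett, Pirutka and Tschinkel \cite{HPT18} found families of fourfolds in which this locus and its complement are both dense. Their irrational fibers are irrational for geometric reasons. Over a nonclosed field, the arithmetic part of the rationality problem is about varieties that become rational over the algebraic closure. For these, the basic question about families is the following.

\begin{question}\label{ques:main}
Let $k$ be $\R$ or a finite extension of $\Q_p$, and let $\pi\colon \Xc \to B$ be a smooth projective morphism over $k$ with geometrically rational fibers. Is $\Rat(\pi)$ open and closed in $B(k)$?
\end{question}

\noindent For $k = \R$, this asks whether the rationality of a geometrically rational variety depends only on its real deformation class. The answer is yes for real surfaces \cite{Com13} and for real intersections of two quadrics in $\P^6$ \cite{HKT22}, where rationality is equivalent to the real locus being nonempty and connected. It is also yes for intersections of two quadrics in $\P^5$, which are rational exactly when they contain a line \cite{HT21, BW23}.

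The closest results in the negative direction are over the field of real Puiseux series. There, Benoist and Pirutka \cite{BP26} and Colliot-Th\'el\`ene, Pirutka and Scavia \cite{CTPS25} constructed geometrically rational varieties that have connected real locus and are not stably rational. Their proofs degenerate along an infinitesimal parameter. Over $\R$ itself, this shows that no finite list of rationality constructions covers the family considered in \cite[\S 1.2]{BP26}, but it does not produce an irrational member. To our knowledge, Question~\ref{ques:main} has been open for each of the fields $k$.

We answer it negatively for all of them.

\begin{theorem}\label{thm:main}
Let $k$ be $\R$ or a finite extension of $\Q_p$, and let $n \geq 6$. There is a smooth projective morphism $\pi\colon \Xc \to B$, where $B$ is a Zariski open subset of an affine space over $k$, whose fibers are geometrically rational of dimension $n$. Moreover, there is an open set $U \subseteq B(k)$ with the following properties.
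\begin{enumerate}
\item Every fiber over $U$ has a $k$-point, and some fiber over $U$ is rational.
\item For $b \in U$ outside a countable union of hypersurfaces, $\Xc_b$ is not stably rational. In fact, it is not universally $\CH_0$-trivial.
\item If $k = \R$, then $U$ is connected and the rational fibers are dense in $U$.
\end{enumerate}
\end{theorem}

\noindent Thus a rational variety can have arbitrarily small deformations that are geometrically rational but not stably rational. Over $\R$, a limit of rational fibers can also be irrational, and the rational locus need not be semialgebraic (Corollary~\ref{cor:real}).

The examples are explicit, and we can say exactly which of them are rational. In the real case the criterion reads as follows.

\begin{theorem}\label{thm:squares}
Let $f \in \R[x,y]$ be a nonzero polynomial that takes only nonnegative values. For the geometrically rational real sixfold
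\[ z_0^2+z_1^2+z_2^2+z_3^2 = \bigl(w^2+f(x,y)\bigr)\bigl(w^2+4f(x,y)\bigr), \]
rationality and stable rationality are both equivalent to $f$ being a sum of three squares in $\R(x,y)$.
\end{theorem}

\noindent For instance, Motzkin's polynomial $1+x^2y^4+x^4y^2-3x^2y^2$ is nonnegative and is not a sum of three squares \cite{CEP71}, so it gives a sixfold that is not stably rational. The polynomial $1+x^6+y^6$ gives a rational one.

The proof uses no degeneration. Instead, we find an obstruction that is defined on every fiber and whose vanishing produces a rational parametrization. It is an unramified class of degree $3$ on a quadric bundle, of the kind introduced by Colliot-Th\'el\`ene and Ojanguren \cite{CTO89} and used for geometrically rational varieties by Pirutka \cite{Pir11}. We choose the bundle so that the class is constant precisely when a fixed quaternion algebra splits over the function field of the surface $w^2+f=0$ (Theorem~\ref{thm:criterion}). This splitting is governed by the Galois invariant part of the Picard group of the surface, which jumps in families. The link between such jumps and sums of three squares is due to Colliot-Th\'el\`ene \cite{CT93}, and the density in Theorem~\ref{thm:main}(3) rests on a theorem of Benoist \cite{Ben18}.

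\subsection*{Conventions and Preliminaries}

All fields have characteristic $0$. Unless we add the word ``geometrically,'' rationality refers to the ground field. A smooth projective variety is \textit{universally $\CH_0$-trivial} if the degree map on $\CH_0$ is an isomorphism after every extension of the ground field. This is a stable birational invariant, and stably rational varieties have this property \cite[Lemme 1.5]{CTP16}.

We write $H^i(K)$ for the Galois cohomology group $H^i(K,\Z/2)$, and $(c) \in H^1(K)$ for the class of $c \in K^*$. For a function field $K/k$, a class in $H^3(K)$ is \textit{unramified} if its residue vanishes at every discrete valuation of $K$ that is trivial on $k$. It is \textit{constant} if it comes from $H^3(k)$. Constant classes are unramified.

Throughout, $Q$ is a quaternion division algebra over $k$, with basis $1,i,j,ij$ and relations $i^2=a$, $j^2=b$, $ij=-ji$. Its class is $[Q]=(a)\cup(b) \in H^2(k)$, and its reduced norm is
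\[ \Nrd(z_0+z_1i+z_2j+z_3ij)=z_0^2-az_1^2-bz_2^2+abz_3^2. \]
A quaternion is \textit{pure} if $z_0=0$. For an extension $K/k$ we put $Q_K = Q\otimes_k K$. This algebra is split if and only if its reduced norm is isotropic, if and only if $[Q_K]=0$.

\section{Reduced norms and unramified classes}

In this section we assemble the ingredients of Theorem~\ref{thm:main}. The central one is the rationality criterion of Theorem~\ref{thm:criterion}, which is valid over any field $k$ that has a quaternion division algebra. After proving it, we build smooth projective models in families and supply polynomials to which the criterion applies.

We will use the following standard results.

\begin{proposition}\label{prop:standard}
Let $K/k$ be a field extension and let $c \in K^*$.
\begin{enumerate}
\item If $v$ is a discrete valuation of $K$, trivial on $k$, with residue field $\kappa$, then the residue of $[Q]\cup(c)$ at $v$ is $v(c)\,[Q_\kappa]$.
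\item If $K'$ is the function field of the quadric $\Nrd(z)=c$ over $K$, then the kernel of $H^3(K)\to H^3(K')$ is generated by $[Q]\cup(c)$.
\item The class $[Q]\cup(c)$ vanishes if and only if $c$ is a reduced norm from $Q_K$.
\item If $K$ is the function field of a smooth projective universally $\CH_0$-trivial variety over $k$, then every unramified class in $H^3(K)$ is constant.
\end{enumerate}
\end{proposition}

\noindent Part (1) is the usual formula for the residue of a symbol. Part (2) is Arason's theorem \cite[Satz 5.6]{Ara75}, applied to the neighbor $\langle 1,-a,-b,ab,-c\rangle$ of the Pfister form $\langle\!\langle a,b,c\rangle\!\rangle$. Part (3) is \cite[Theorem 12.2]{MS82}, and part (4) is \cite[Theorem 2.11]{Mer08}.

Here are the varieties that we study.

\begin{definition}\label{def:Y}
Let $f \in k[x,y]$ be nonzero. Put
\[ F=k(x,y), \qquad E=F(w), \qquad g_1=w^2+f, \qquad g_2=w^2+4f. \]
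We define $Y_f \subseteq \A^7_k$ to be the hypersurface
\[ \Nrd(z)=g_1g_2 \]
in the coordinates $x,y,w,z_0,z_1,z_2,z_3$.
\end{definition}

The variety $Y_f$ is geometrically integral of dimension $6$, and $k(Y_f)$ is the function field of a smooth quadric over $E$. This quadric becomes isotropic after adjoining $\sqrt a$. Hence $Y_f$ is rational over $k(\sqrt a)$, and in particular it is geometrically rational.

Our first step is to exhibit an unramified class on $Y_f$.

\begin{lemma}\label{lem:unramified}
Suppose that $f$ is a reduced norm from $Q_F$. Then $\alpha \coloneqq [Q]\cup(g_1)$ is unramified in $H^3(k(Y_f))$.
\end{lemma}

\begin{proof}
Let $K=k(Y_f)$, and let $v$ be a discrete valuation of $K$, trivial on $k$, with residue field $\kappa$. By Proposition~\ref{prop:standard}(1), we may assume that $v(g_1)$ is odd, and we must prove that $Q_\kappa$ is split.

It suffices to find a nonzero reduced norm from $Q_K$ of odd valuation. Indeed, suppose that $v(\Nrd(u))$ is odd. Scaling $u$ by an element of $K^*$ does not change this parity, so we may assume that the coordinates of $u$ have minimal valuation $0$. Then $v(\Nrd(u))>0$, and $u$ reduces to a nonzero element of $Q_\kappa$ of norm zero. Thus $Q_\kappa$ is split.

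If $v(g_2)$ is even, then the reduced norm $g_1g_2=\Nrd(z)$ has odd valuation, and we are done. Assume now that $v(g_1)$ and $v(g_2)$ are both odd, and compare $v(f)$ with $2v(w)$.
\begin{itemize}
\item If $2v(w)<v(f)$, then $v(g_1)=2v(w)$ is even, which is excluded.
\item If $2v(w)=v(f)$, then $v(g_1)$ and $v(g_2)$ are both at least $v(f)$. Since $g_2-g_1=3f$, one of them equals the even number $v(f)$, which is also excluded.
\end{itemize}
Therefore $v(f)<2v(w)$, and $v(f)=v(g_1)$ is odd. By hypothesis $f$ is a reduced norm, so again $Q_\kappa$ is split.
\end{proof}

It turns out that $\alpha$ is the only obstruction to rationality.

\begin{theorem}\label{thm:criterion}
Let $f \in k[x,y]$ be a nonzero polynomial. Assume that $f$ is a reduced norm from $Q_F$ and that $-f$ is not a square in $F$. The following are equivalent:
\begin{enumerate}
\item $f$ is the reduced norm of a pure quaternion in $Q_F$;
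\item $Y_f$ is rational;
\item $Y_f$ is stably rational;
\item the smooth projective models of $Y_f$ are universally $\CH_0$-trivial;
\item $Q$ splits over $L \coloneqq F(\sqrt{-f})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $f=\Nrd(q)$ with $q$ pure. Then $\Nrd(w+q)=g_1$ and $\Nrd(w+2q)=g_2$. So
\[ z=(w+q)(w+2q) \]
is an $E$-point of the smooth quadric $\Nrd(z)=g_1g_2$. This quadric is therefore rational over $E=k(x,y,w)$, and (2) follows. The implications $(2)\Rightarrow(3)\Rightarrow(4)$ hold in general.

Assume (4). By Lemma~\ref{lem:unramified} and Proposition~\ref{prop:standard}(4), there is a class $\gamma\in H^3(k)$ such that $[Q]\cup(g_1)-\gamma \in H^3(E)$ vanishes in $H^3(k(Y_f))$. By Proposition~\ref{prop:standard}(2), this difference is either $0$ or $[Q]\cup(g_1g_2)$. As $H^3(E)$ is killed by $2$, we obtain
\[ [Q]\cup(g_m)=\gamma \quad\text{in } H^3(E) \]
for $m=1$ or $m=2$. Since $-f$ is not a square, $g_m$ is an irreducible polynomial in $F[w]$. It defines a discrete valuation of $E$, and for either value of $m$ the residue field is isomorphic to $L$ over $F$. The residue of the left side at this valuation is $[Q_L]$, and the residue of $\gamma$ is zero. This proves (5).

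Finally, assume (5). The algebra $Q_F$ is a division algebra because $F/k$ is purely transcendental. A quadratic extension that splits a quaternion division algebra embeds in it \cite[Proposition 1.2.3]{GS17}. Hence there is $q\in Q_F\setminus F$ with $q^2=-f$. A noncentral quaternion with central square is pure, and then $\Nrd(q)=-q^2=f$. This proves (1).
\end{proof}

\begin{remark}
The factor $g_1$ alone gives nothing, because $\Nrd(z)=w^2+f$ is always rational: the form $\Nrd(z)-w^2$ is isotropic over $k$. The second factor is what makes $\alpha$ a candidate obstruction. We chose it so that $g_1=0$ and $g_2=0$ are isomorphic surfaces. Consequently a single condition on $f$ makes both factors reduced norms.
\end{remark}

We now put the varieties $Y_f$ into a family. Let $B$ be the open subset of the $28$-dimensional space of sextic forms $G(x_0,x_1,x_2)$ on which the plane curve $C_G=\{G=0\}$ is smooth. For $G\in B(k)$ we write
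\[ f_G=G(1,x,y). \]
This polynomial is irreducible, so $-f_G$ is not a square in $F$. A resolution over some unspecified open subset of $B$ would not be enough for us, since we need to keep particular rational fibers. The next lemma gives a model over all of $B$.

\begin{lemma}\label{lem:family}
There is a smooth projective morphism $\pi\colon\Xc\to B$ with geometrically integral fibers such that, for every $G \in B(k)$, the fiber $\Xc_G$ contains $Y_{f_G}\cap\{f_G\neq0\}$ as a dense open subset. All fibers of $\pi$ are geometrically rational.
\end{lemma}

\begin{proof}
Consider the geometrically integral hypersurface
\[ W_0=\left\{\Nrd(z)=(w^2+s)(w^2+4s)\right\}\subseteq \A^1_s\times\A^5_{w,z}, \]
with the $\Gm$-action $\lambda\cdot(s,w,z)=(\lambda^6s,\lambda^3w,\lambda^6z)$. Its open subset $W^\circ=W_0\cap\{s\neq0\}$ is smooth, because $(w^2+s)(w^2+4s)$ has distinct roots in $w$ when $s \neq 0$. The action extends to the closure of $W_0$ in $\A^1\times\P^5$.

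Apply functorial resolution of singularities to this closure \cite[Theorem 3.36 and Proposition 3.9.1]{Kol07}. We get a smooth geometrically integral $\Gm$-variety $W\supseteq W^\circ$ with an equivariant projective morphism $W\to\A^1_s$. The resolution is a sequence of blow-ups with invariant centers, so $W$ carries a linearized line bundle that is ample over $\A^1_s$.

Let $T=B\times(\A^3\setminus\{0\})$, with $\Gm$ scaling the second factor. The evaluation map
\[ T\longrightarrow B\times\A^1_s,\qquad (G,\xi)\longmapsto (G,G(\xi)), \]
is equivariant. It is also smooth. Indeed, the gradient of $G$ at $\xi$ is nonzero by Euler's formula if $G(\xi)\neq0$, and by the smoothness of $C_G$ if $G(\xi)=0$. It follows that $\widetilde{\Xc}=T\times_{\A^1_s}W$ is smooth over $B\times W$, and hence over $B$.

The projection $T\to B\times\P^2$ is a Zariski locally trivial $\Gm$-torsor. So $\widetilde{\Xc}\to T$, together with its linearized relatively ample line bundle, descends to a projective morphism $\Xc\to B\times\P^2$. The composite $\pi\colon\Xc\to B$ is projective. It is smooth because $\widetilde{\Xc}\to\Xc$ is a $\Gm$-torsor.

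Fix a geometric point $G$ of $B$. Since $\widetilde{\Xc}_G\to W$ is smooth, every irreducible component of $\widetilde{\Xc}_G$ dominates $W$, and therefore meets the preimage of $W^\circ$. That preimage is
\[ \left\{(\xi,w,z) \ \middle|\ G(\xi)\neq0,\ \Nrd(z)=\bigl(w^2+G(\xi)\bigr)\bigl(w^2+4G(\xi)\bigr)\right\}, \]
which is irreducible. Thus $\Xc_G$ is integral. Restricting to the chart $\xi_0=1$ identifies $Y_{f_G}\cap\{f_G\neq0\}$ with an open subset of $\Xc_G$, and this identification is defined over $k$ when $G \in B(k)$. Geometric rationality now follows from the discussion after Definition~\ref{def:Y}.
\end{proof}

The irrational fibers will come from the Noether--Lefschetz theorem. The following argument is Colliot-Th\'el\`ene's \cite{CT93}, who gave it for $k=\R$.

\begin{lemma}\label{lem:NL}
If the coefficients of $G\in B(k)$ are algebraically independent over $\Q$, then $Q$ does not split over $F(\sqrt{-f_G})$.
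\end{lemma}

\begin{proof}
The field in question is the function field of the smooth K3 surface
\[ D=\{w^2+G=0\}\subseteq\P(1,1,1,3). \]
Let $h \in \Pic(D)$ be the pullback of $\O_{\P^2}(1)$. The double cover of $\P^2_\C$ branched along a very general sextic has Picard group $\Z h$ \cite{Bui83}. Choose such a complex sextic with algebraically independent coefficients. Then both it and $G$ are obtained from the generic sextic over $\Q$ by extension of scalars. The Picard group of a K3 surface does not change under extensions of algebraically closed fields, so $\Pic(D_{\bar k})=\Z h$.

The Hochschild--Serre spectral sequence gives an exact sequence
\[ \Pic(D)\longrightarrow\Pic(D_{\bar k})^{\Gal(\bar k/k)}\longrightarrow\Br(k)\longrightarrow\Br(D). \]
The first map is surjective because $h$ is defined over $k$, so the last map is injective. Since $D$ is smooth, $\Br(D)$ injects into $\Br(k(D))$. Hence $Q$ remains nonsplit over $k(D)$.
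\end{proof}

It remains to find an open set of sextics that are reduced norms. Over $\R$ this is classical. Over a $p$-adic field we work near the diagonal sextic
\begin{equation}\label{eq:G0}
G_0=\Nrd\bigl(x_0^3\,i+x_1^3\,j+x_2^3\,ij\bigr)=-ax_0^6-bx_1^6+abx_2^6,
\end{equation}
which lies in $B(k)$.

\begin{lemma}\label{lem:padic}
Let $k$ be a finite extension of $\Q_p$, and scale $i$ and $j$ so that $|a|,|b|\leq1$. Let $G\in B(k)$ be such that every coefficient of $G-G_0$ has absolute value less than $|4ab|$. Then $f_G$ is a reduced norm from $Q_F$.
\end{lemma}

\begin{proof}
We first show that $C_G$ has no closed point of odd degree. Let $k'/k$ be a finite extension of odd degree, and extend the absolute value to $k'$. Then $Q_{k'}$ is a division algebra, and $|q|\coloneqq|\Nrd(q)|^{1/2}$ is an ultrametric absolute value on it. For a pure quaternion $q=q_1i+q_2j+q_3ij$, we have
\[ qi+iq=2aq_1,\qquad qj+jq=2bq_2,\qquad q(ij)+(ij)q=-2abq_3. \]
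Since $|i|=|a|^{1/2}$ and $|j|=|b|^{1/2}$, these identities give
\[ |\Nrd(q)|\geq|4ab|\max(|q_1|,|q_2|,|q_3|)^2. \]
For nonzero $\xi\in(k')^3$, it follows that
\[ |G_0(\xi)|\geq|4ab|\max_l|\xi_l|^6>|(G-G_0)(\xi)|. \]
Thus $G(\xi)\neq0$, as claimed.

The index of $C_G$, meaning the greatest common divisor of the degrees of its closed points, is therefore even. By a theorem of Roquette and Lichtenbaum \cite[Theorem 3]{Lic69}, the kernel of $\Br(k)\to\Br(k(C_G))$ has order equal to this index. As $\Br(k)\cong\Q/\Z$, the kernel contains the class of $Q$.

By Proposition~\ref{prop:standard}(1), the class $[Q]\cup(f_G)\in H^3(F)$ now has zero residue along every irreducible curve in $\A^2_k$. Two applications of Faddeev's exact sequence \cite[Corollary 6.9.3]{GS17} show that it is constant. But $H^3(k)=0$, since $k$ has cohomological dimension $2$. We conclude by Proposition~\ref{prop:standard}(3).
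\end{proof}

\section{Proofs of main results}

We begin with the real criterion.

\begin{proof}[Proof of Theorem~\ref{thm:squares}]
Take $a=b=-1$, so that $Q$ is the algebra of Hamilton quaternions and the sixfold is $Y_f$. Reduced norms are the sums of four squares, and reduced norms of pure quaternions are the sums of three squares. By Hilbert's theorem \cite{Hil93, Pfi67}, every nonnegative polynomial in two variables is a sum of four squares in $\R(x,y)$. Also, $-f$ is not a square because it takes negative values. The statement is then the equivalence of (1), (2) and (3) in Theorem~\ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking a product with $\P^{n-6}$ preserves all the assertions, so we may assume that $n=6$. Let $Q$ be the quaternion division algebra over $k$, with $a=b=-1$ in the real case and $|a|,|b| \leq 1$ in the $p$-adic case. Let $\pi\colon\Xc\to B$ be the family of Lemma~\ref{lem:family}.

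If $k=\R$, let $U\subseteq B(\R)$ be the set of positive definite sextics with $C_G$ smooth. If $k$ is $p$-adic, let $U \subseteq B(k)$ be the set of sextics that satisfy the hypothesis of Lemma~\ref{lem:padic}. In both cases $U$ is open and contains the sextic $G_0$ of \eqref{eq:G0}. For every $G\in U$, the polynomial $f_G$ is a reduced norm from $Q_F$, by Hilbert's theorem or by Lemma~\ref{lem:padic}. So Theorem~\ref{thm:criterion} applies to every fiber over $U$.

To prove (1), fix $G \in U$ and choose $(x,y,w)\in k^3$ with $f_G\,g_1g_2\neq0$. The value of $g_1g_2$ there is a reduced norm from $Q$. In the real case this is because the value is positive, and in the $p$-adic case it is because $\Nrd\colon Q\to k$ is surjective. Hence $\Xc_G(k)\neq\emptyset$. By \eqref{eq:G0}, the polynomial $f_{G_0}$ is the reduced norm of a pure quaternion, so $\Xc_{G_0}$ is rational.

For (2), suppose that $G\in U$ lies on none of the countably many hypersurfaces defined over $\Q$. Then its coefficients are algebraically independent over $\Q$. By Lemma~\ref{lem:NL}, condition (5) of Theorem~\ref{thm:criterion} fails. Therefore $\Xc_G$ is neither stably rational nor universally $\CH_0$-trivial. Such points $G$ are dense in $U$ by the Baire category theorem.

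For (3), let $k=\R$, and let $P$ be the open convex cone of all positive definite sextics. If $G\in P\setminus U$, then $C_G$ is singular at a nonreal point, and hence also at its conjugate. Being singular at two distinct points imposes $6$ independent linear conditions on sextics, while a nonreal point of $\P^2$ depends on $4$ real parameters. So the closed semialgebraic subset $P\setminus U$ has codimension at least $2$ in $P$, and $U$ is connected.

Benoist \cite[Theorem 0.1]{Ben18} proved that, among the nonnegative polynomials of degree at most $6$ in $\R[x,y]$, those that are sums of three squares in $\R(x,y)$ are dense. The map $G \mapsto f_G$ identifies $U$ with an open set of such nonnegative polynomials. By Theorem~\ref{thm:squares}, the rational fibers are dense in $U$.
\end{proof}

Over the reals, it follows that rationality cannot be read off from the action of complex conjugation on the underlying manifold, and that it is not cut out by polynomial inequalities in the parameters.

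\begin{corollary}\label{cor:real}
For $k=\R$, the family of Theorem~\ref{thm:main} has the following properties.
\begin{enumerate}
\item The manifolds $\Xc_b(\C)$ for $b\in U$ are all diffeomorphic, equivariantly for complex conjugation. The real loci $\Xc_b(\R)$ are nonempty and connected.
\item The locus $\Rat(\pi)$ is neither open, nor closed, nor semialgebraic. The same holds for the locus of stably rational fibers.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $U$ is connected, the first assertion of (1) is Ehresmann's theorem in its equivariant form. One of the fibers is rational, so its real locus is nonempty and connected, and the same is then true of the others. Each of the two loci in (2) meets $U$ in a dense subset with empty interior. Such a subset is not open, closed or semialgebraic.
\end{proof}

\begin{remark}
One parameter is enough to answer Question~\ref{ques:main}. Choose $G_1\in U$ with algebraically independent coefficients, and put $G_t=(1-t)G_0+tG_1$. A nonzero polynomial over $\Q$ in the coefficients of $G_t$ does not vanish at $t=1$, so it vanishes for only finitely many $t$. Thus $\Xc_{G_0}$ is rational, while $\Xc_{G_t}$ is not stably rational for all but countably many small $t\in k$.
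\end{remark}

We do not know whether the rational fibers are dense in some open set when $k$ is $p$-adic. Nor do we know the answer to Question~\ref{ques:main} in dimensions $3$, $4$ and $5$. In particular, our method does not decide the rationality over $\R$ of the threefolds of \cite{CTP24, BP26}. We close with a natural candidate in dimension $4$.

\begin{example}
For a positive definite sextic $G$ with $C_G$ smooth, consider the real fourfold
\[ z_1^2+z_2^2+z_3^2=f_G(x,y). \]
It is geometrically rational. If $f_G$ is a sum of three squares in $\R(x,y)$, then the projection to the $(x,y)$-plane is a quadric surface bundle with a rational section, so the fourfold is rational. By Benoist's theorem, this happens for a dense set of $G$. If the converse held, as it does for the sixfolds of Theorem~\ref{thm:squares}, then the very general member would be irrational. Our argument does not reach this case, since the class $\alpha$ requires the additional variable $w$.
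\end{example}

\begin{thebibliography}{CTPS25}

\bibitem[Ara75]{Ara75}
J.~Kr. Arason, \emph{Cohomologische Invarianten quadratischer Formen}, J. Algebra \textbf{36} (1975), 448--491.

\bibitem[Ben18]{Ben18}
O.~Benoist, \emph{Sums of three squares and Noether--Lefschetz loci}, Compos. Math. \textbf{154} (2018), 1048--1065.

\bibitem[BP26]{BP26}
O.~Benoist and A.~Pirutka, \emph{On the rationality of some real threefolds}, J. Inst. Math. Jussieu \textbf{25} (2026), 1555--1577.

\bibitem[BW23]{BW23}
O.~Benoist and O.~Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{56} (2023), 1029--1084.

\bibitem[Bui83]{Bui83}
A.~Buium, \emph{Sur le nombre de Picard des rev\^etements doubles des surfaces alg\'ebriques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{296} (1983), 361--364.

\bibitem[CEP71]{CEP71}
J.~W.~S. Cassels, W.~J. Ellison, and A.~Pfister, \emph{On sums of squares and on elliptic curves over function fields}, J. Number Theory \textbf{3} (1971), 125--149.

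\bibitem[CT93]{CT93}
J.-L. Colliot-Th\'el\`ene, \emph{The Noether--Lefschetz theorem and sums of $4$ squares in the rational function field $\R(x,y)$}, Compositio Math. \textbf{86} (1993), 235--243.

\bibitem[CTO89]{CTO89}
J.-L. Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

\bibitem[CTP16]{CTP16}
J.-L. Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension $3$: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[CTP24]{CTP24}
J.-L. Colliot-Th\'el\`ene and A.~Pirutka, \emph{Certaines fibrations en surfaces quadriques r\'eelles}, arXiv:2406.00463 (2024).

\bibitem[CTPS25]{CTPS25}
J.-L. Colliot-Th\'el\`ene, A.~Pirutka, and F.~Scavia, \emph{Vari\'et\'es r\'eelles connexes non stablement rationnelles}, arXiv:2505.21477 (2025).

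\bibitem[Com13]{Com13}
A.~Comessatti, \emph{Fondamenti per la geometria sopra le superficie razionali dal punto di vista reale}, Math. Ann. \textbf{73} (1913), 1--72.

\bibitem[GS17]{GS17}
P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, second ed., Cambridge Studies in Advanced Mathematics, vol. 165, Cambridge University Press, 2017.

\bibitem[HKT22]{HKT22}
B.~Hassett, J.~Koll\'ar, and Yu. Tschinkel, \emph{Rationality of even-dimensional intersections of two real quadrics}, Comment. Math. Helv. \textbf{97} (2022), 183--207.

\bibitem[HPT18]{HPT18}
B.~Hassett, A.~Pirutka, and Yu. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[HT21]{HT21}
B.~Hassett and Yu. Tschinkel, \emph{Rationality of complete intersections of two quadrics over nonclosed fields}, with an appendix by J.-L. Colliot-Th\'el\`ene, Enseign. Math. \textbf{67} (2021), 1--44.

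\bibitem[Hil93]{Hil93}
D.~Hilbert, \emph{\"Uber tern\"are definite Formen}, Acta Math. \textbf{17} (1893), 169--197.

\bibitem[Kol07]{Kol07}
J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Annals of Mathematics Studies, vol. 166, Princeton University Press, 2007.

\bibitem[Lic69]{Lic69}
S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969), 120--136.

\bibitem[Mer08]{Mer08}
A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. (2) \textbf{78} (2008), 51--64.

\bibitem[MS82]{MS82}
A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[Pfi67]{Pfi67}
A.~Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. \textbf{4} (1967), 229--237.

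\bibitem[Pir11]{Pir11}
A.~Pirutka, \emph{Sur le groupe de Chow de codimension deux des vari\'et\'es sur les corps finis}, Algebra Number Theory \textbf{5} (2011), 803--817.

\end{thebibliography}

\end{document}
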